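\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{remarkno}{Remark}

\newcommand{\G}{\mathcal{G}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ball}{\mathbb{B}}
\newcommand{\eps}{\epsilon}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle #1|}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\fro}[1]{\|#1\|_{\mathrm F}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\polylog}{polylog}

\title{Optimal Solovay--Kitaev compilation for every universal gate set,\\ using measurements}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the cost of implementing a unitary on a fixed number of qubits, with error $\eps$, using gates from a fixed finite universal set.

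The Solovay--Kitaev algorithm achieves $O(\log^c(1/\eps))$ gates, and it is a long-standing problem whether an efficient algorithm can achieve $c=1$. The best published exponent for general gate sets is Kuperberg's $1.44042\ldots+o(1)$, which needs the gate set to be closed under inverses. Efficient algorithms with $c=1$ are known for particular gate sets, such as Clifford+$T$, and depend on their exact algebraic structure.

We settle the problem for circuits that may measure ancillas and act on the outcomes. For \emph{every} universal gate set, with or without inverses, we give a polynomial-time compiler whose output has expected cost $O(\log(1/\eps))$ and uses $O(\log^*(1/\eps))$ ancillas. The cost is optimal for every gate set with algebraic entries. It follows that a circuit with $m$ gates can be translated into any universal gate set at worst-case cost $O(m\log(m/\eps))$, provided that $m$ is at least polylogarithmic in $1/\eps$. The problem for circuits without ancillas is not resolved here.

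The proof replaces group commutators by a covering argument for contracting maps, which Bez\'akov\'a, Galanis, Goldberg and \v{S}tefankovi\v{c} used to prove the inapproximability of the independent set polynomial.
\end{abstract}

\section{Introduction}

The Solovay--Kitaev theorem~\cite{Kitaev,KSV,DN} is one of the basic results of quantum computation. It says that any universal set of gates can simulate any other with polylogarithmic overhead. This paper is about the exact order of that overhead.

A \emph{gate set} $\G$ is a finite set of unitaries on qubits, each of which may be applied to any ordered tuple of distinct qubits of the right size. It is \emph{universal} if there is an $n_0$ such that, for all $N\geq n_0$, the $N$-qubit circuits over $\G$ are dense in $\mathrm U(2^N)$ up to global phase. Suppose that we wish to approximate a unitary on a fixed number of qubits to within $\eps$. The following is known.
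\begin{enumerate}
\item If $\G$ is closed under inverses, then a circuit with $O(\log^c(1/\eps))$ gates can be found efficiently for every $c>1.44042\ldots$. This is due to Kuperberg~\cite{Kuperberg}, who improved the exponent $3+o(1)$ of Kitaev, Shen and Vyalyi~\cite{KSV}.
\item Without inverses, the first efficient algorithm is due to Bouland and Giurgic\u{a}-Tiron~\cite{BGT}. Its exponent is about $8.62$ for one qubit and grows with the dimension. Bouland, Shyaka and Zhang~\cite{BSZ} recently broke the cubic barrier in this setting as well.
\item If the gates have algebraic entries, then circuits with $O(\log(1/\eps))$ gates exist, by work of Harrow, Recht and Chuang~\cite{HRC} and Bourgain and Gamburd~\cite{BG}. The proof does not give an efficient way to find them.
\item For particular gate sets, $O(\log(1/\eps))$ is achieved efficiently, either without ancillas~\cite{RS}, with ancillas~\cite{KMM}, or in expectation with ancillas and measurements~\cite{BRS,HL}. See also~\cite{Chau}. These algorithms use the arithmetic of the gates or the presence of exact gates such as Toffoli.
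\end{enumerate}
Nielsen and Chuang~\cite[Appendix~3]{NC} asked for an efficient procedure that attains $O(\log(1/\eps))$, and lowering the exponent for arbitrary gate sets is again posed as an open problem in~\cite{BGT}. As far as we know, no better exponent than those in the first two items has been published for general gate sets, even if ancillas and measurements are allowed.

Our main result is that, once they are allowed, the exponent is $1$ for every universal gate set. We use the following standard model.

\begin{definition}\label{def:adaptive}
An \emph{adaptive circuit} over $\G$ acts on some data qubits and on ancillas that start in state $\ket0$. A step applies a gate from $\G$, measures one qubit in the computational basis, or resets one qubit to $\ket0$. A classical controller chooses each step, and decides when to halt, from the earlier outcomes. The \emph{cost} of a run is its number of steps. The circuit \emph{implements $U$ with error $\eps$} if the channel that it induces on the data qubits is within $\eps$ of $\varrho\mapsto U\varrho U^\dagger$ in the diamond norm.
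\end{definition}

There is no postselection in this definition: all runs contribute to the channel. Bounds on the expected cost are always meant to hold for every input state. We study the following problem, for fixed $\G$ and $n$.

\begin{description}\itemsep0pt
\item[\normalfont\it Name] $\mathsf{Compile}(\G,n)$.
\item[\normalfont\it Instance] A unitary $U$ on $n$ qubits and a rational $\eps\in(0,1/4)$.
\item[\normalfont\it Output] An adaptive circuit over $\G$ that implements $U$ with error $\eps$.
\end{description}

As usual, we assume that the entries of $U$ and of the gates can be obtained to $p$ bits in time polynomial in $p$. They need not be algebraic. We write $\log^*$ for the iterated logarithm.

\begin{theorem}\label{thm:main}
Let $\G$ be any universal gate set and let $n\geq1$. There is an algorithm that solves $\mathsf{Compile}(\G,n)$ in time $\polylog(1/\eps)$ and whose output has expected cost $O(\log(1/\eps))$. The output uses $O(\log^*(1/\eps))$ ancillas, and every run has cost at most $\polylog(1/\eps)$.
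\end{theorem}

\begin{remarkno}
Almost all of this cost is spent on ancillas before the data is touched. The expected number of gates that act on the data qubits is only polynomial in $\log\log(1/\eps)$.
\end{remarkno}

For long circuits, the bound in expectation becomes a bound in the worst case.

\begin{corollary}\label{cor:circuits}
Let $\G$ be any universal gate set and let $n\geq1$. There is a constant $c$ with the following property. Given $\eps\in(0,1/4)$ and a circuit consisting of $m$ arbitrary unitaries on at most $n$ qubits each, one can construct in polynomial time an adaptive circuit over $\G$ that implements it with error $\eps$, and in which every run has cost
\[O\big(m\log(m/\eps)+\log^{c+1}(m/\eps)\big).\]
In particular, the cost is $O(m\log(m/\eps))$ whenever $m\geq\log^c(m/\eps)$.
\end{corollary}

The expected cost in Theorem~\ref{thm:main} cannot be improved in general. For Clifford+$T$ this was proved by Beverland, Campbell, Howard and Kliuchnikov~\cite{BCHK}. A simple version of their argument applies to all algebraic gate sets.

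\begin{theorem}\label{thm:lower}
Let $\G$ be a gate set with algebraic entries. For every sufficiently small $\eps>0$ there is a one-qubit unitary $U$ such that every adaptive circuit over $\G$ that implements $U$ with error $\eps$ has expected cost $\Omega(\log(1/\eps))$, regardless of its number of ancillas.
\end{theorem}

We stress that Theorem~\ref{thm:main} relies on measurements, and that for a single gate it bounds the expected cost. It does not improve the length of ancilla-free words over $\G$, which is the setting of~\cite{Kuperberg,BGT,BSZ}.

\subsection{Proof approach}

Our starting point is an idea from approximate counting. Bez\'akov\'a, Galanis, Goldberg and \v{S}tefankovi\v{c}~\cite[Section~5.1]{BGGS} needed small graphs whose partition-function ratios approximate a given complex number very accurately. They had only gadgets of constant accuracy. Their solution was to find contracting maps $\Phi_1,\ldots,\Phi_s$ whose images cover a ball. A target in the ball can then be pulled back through these maps as often as desired without leaving the ball. Applying the chosen maps in the forward direction, from any starting point, hits the target with an error that is exponentially small in the number of maps. What matters is that the gadgets are \emph{known} precisely, and not that they are close to any ideal.

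Unitaries are isometries, so the idea does not apply to words over $\G$. A circuit followed by a successful measurement, however, can contract the space of states. In this way $O(k)$ gates determine a prescribed state to $k$ bits. Two obstacles remain. First, the probability that all measurements succeed is exponentially small. We overcome this by assembling the chain of contractions in nested blocks, in such a way that failures rarely destroy much work. Second, we need a gate, not a state, and we have no exact gate with which to teleport it. We show that a state can be tuned to cancel the error of the inexact circuit that couples it to the data, while also making every failure reversible.

Several ingredients have well-known precedents. Applying a gate by consuming a prepared state goes back to Gottesman and Chuang~\cite{GC}. Recovering from a heralded failure is the principle of repeat-until-success circuits~\cite{PS}, and using a rare but expensive correction is the ``fallback'' of Bocharov, Roetteler and Svore~\cite{BRS}. The criterion for reversing a measurement is that of Nielsen and Caves~\cite{NCaves}. Nested restarts are familiar from quantum repeaters~\cite{BDCZ}, and our coupling circuit has the form used for linear combinations of unitaries~\cite{CW}.

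Section~\ref{sec:outline} states the two propositions on which the proof rests and explains the ideas behind them. Section~\ref{sec:prelim} fixes conventions. Sections~\ref{sec:states} and~\ref{sec:inject} prove the propositions, and Section~\ref{sec:main} deduces Theorem~\ref{thm:main} and Corollary~\ref{cor:circuits}. Section~\ref{sec:lower} contains the lower bound.

\section{Proof Outline}\label{sec:outline}

A \emph{register} consists of $t$ qubits, where $t\geq n_0$ is a constant that depends on $\G$ and $n$. We write $D=2^t$, and $\ket0\in\C^D$ denotes the all-zero state of a register. For a vector $z\in\C^D$ orthogonal to $\ket0$, let
\[v(z)=\ket0+z,\qquad \hat v(z)=v(z)/\norm{v(z)}.\]

\subsection{Preparing a state at logarithmic cost}

The first proposition says that states near $\ket0$ can be prepared at the optimal cost.

\begin{proposition}\label{prop:state}
Let $\G$ be universal and let $t\geq n_0$. There is an algorithm which, given $\delta\in(0,1/2)$ and a vector $z\perp\ket0$ with rational coordinates and $\norm z\leq1/160$, outputs in polynomial time an adaptive circuit over $\G$ with the following properties. It has no data qubits, uses $O(\log^*(1/\delta))$ ancillas and has expected cost $O(\log(1/\delta))$. When it halts, one register holds a pure state that is within $\delta$ of $\hat v(z)$, up to phase.
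\end{proposition}

The output state is proportional to $M_1M_2\cdots M_{2L-1}\ket0$, where $L=O(\log(1/\delta))$ and each $M_j$ is a $D\times D$ matrix close to $\ket0\bra0$. Such matrices are contractions in the coordinate $z$, and the covering argument tells us how to choose them. The odd-numbered matrices are realised as states of two registers. The even-numbered ones are realised as measurements that join two such states.

The joins can be performed in any order. We first build short blocks, then join these into longer blocks, and so on, restarting only the current block after a failure. A join between long blocks must be very reliable, which means that it must be compiled accurately. But there are so few of these joins that the ordinary Solovay--Kitaev algorithm is good enough for them.

\subsection{From a state to a gate}

To use a prepared \emph{program} state, we apply a circuit $G$ to the program and the data. We then measure the program qubits one by one, and \emph{stop at the first outcome $1$}. This is the measurement with the $t+1$ projectors
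\begin{equation}\label{eq:proj}
\Pi_0=\ket{0^t}\bra{0^t},\qquad \Pi_q=\ket{0^{q-1}1}\bra{0^{q-1}1}\otimes I\quad(1\leq q\leq t).
\end{equation}
We use the same symbols for their tensor products with the identity on the data.

\begin{proposition}\label{prop:inject}
Let $n\geq1$ and let $t$ satisfy $2^t\geq1+t(4^n-1)$. There is a $b_0>0$ such that, for every $n$-qubit unitary $U$ and every $b\in(0,b_0]$, there is an explicit unitary $G_b$ on $t+n$ qubits with the following property.

For every unitary $G$ with $\norm{G-G_b}\leq b^4$ there is a $z\perp\ket0$ with $\norm z\leq\sqrt t\,b^2$ such that the isometry $V:\psi\mapsto G(\hat v(z)\otimes\psi)$ satisfies
\begin{enumerate}
\item\label{it:success} $\Pi_0V$ is a scalar multiple of the map $\psi\mapsto\ket0\otimes U\psi$, and
\item\label{it:failure} for $1\leq q\leq t$, $V^\dagger\Pi_qV=p_qI$ for some $p_q\in[b^2/2,2b^2]$.
\end{enumerate}
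The vector $z$ can be computed to $p$ bits in time polynomial in $p$ and $\log(1/b)$.
\end{proposition}

Both conclusions are exact, although $G$ is not. On outcome $0$, the gate $U$ has been applied. On any other outcome, the data has been encoded by a known isometry, and we can decode it with the ordinary Solovay--Kitaev algorithm. Taking $b$ to be an inverse power of $\log(1/\eps)$ makes the expected cost of decoding constant, while $G$ remains cheap.

The stopping rule is what makes this possible. Each outcome imposes $4^n-1$ real conditions on the program, which has $2(2^t-1)$ real parameters. If all $t$ qubits were always measured, there would be more conditions than parameters. With only $t+1$ outcomes there is room to satisfy them all.

\subsection{Dependencies between results}

\begin{center}
\begin{tabular}{|l|l|}
\hline
Result & Uses\\
\hline
Theorem~\ref{thm:main} & Propositions~\ref{prop:state} and~\ref{prop:inject}, Theorem~\ref{thm:SK}\\
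Corollary~\ref{cor:circuits} & Theorem~\ref{thm:main}\\
Proposition~\ref{prop:state} & Lemmas~\ref{lem:contract}, \ref{lem:cover}, \ref{lem:chain} and~\ref{lem:join}, Theorem~\ref{thm:SK}\\
Lemma~\ref{lem:chain} & Lemmas~\ref{lem:contract} and~\ref{lem:cover}, Theorem~\ref{thm:SK}\\
Lemma~\ref{lem:join} & Lemma~\ref{lem:ends}\\
\hline
\end{tabular}
\end{center}

\section{Preliminaries}\label{sec:prelim}

\subsection{Norms and constants}

We write $\norm\cdot$ for the Euclidean norm of a vector and the operator norm of a matrix, and $\fro\cdot$ for the Frobenius norm. Recall that $\norm A\leq\fro A$ and that $\fro{AB}$ is at most each of $\norm A\,\fro B$ and $\fro A\,\norm B$. Isometries that are within $\eta$ in operator norm give channels that are within $2\eta$ in diamond norm. Constants implicit in $O(\cdot)$ may depend on $\G$, $n$ and $t$, but on nothing else.

\subsection{Polylogarithmic compilation}

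The only result that we import is the inverse-free Solovay--Kitaev theorem. The value of its exponent is immaterial.

\begin{theorem}[Bouland and Giurgic\u{a}-Tiron \cite{BGT}]\label{thm:SK}
Let $\G$ be universal and let $N\geq n_0$. There is a constant $c$ and an algorithm which, given $W\in\mathrm U(2^N)$ and $\eta\in(0,1/2)$, outputs in time $\polylog(1/\eta)$ an $N$-qubit circuit over $\G$ with $O(\log^c(1/\eta))$ gates that is within $\eta$ of $W$ in operator norm, up to global phase.
\end{theorem}

The theorem is stated in~\cite{BGT} for finite sets that densely generate $\mathrm{SU}(2^N)$, and the form above follows by rescaling the gates to have determinant $1$. We apply it with $N\in\{t,2t,t+n\}$, and we fix an integer $c\geq1$ that is valid in all three cases.

Global phases have no physical effect. So, after running the algorithm with error $\eta/2$, we may attach a known phase to the matrix $G$ of the circuit and assume that $\norm{G-W}\leq\eta$. However large $\eta$ is, the matrix $G$ itself can be computed efficiently to any desired number of bits.

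\subsection{Matrices as states and measurements}\label{sec:realise}

Let $M$ be a $D\times D$ matrix with $\fro M=1$. A unitary circuit $G$ on two registers \emph{realises $M$ as a state} if
\[G\ket0\ket0=\ket M:=\sum_{x,y}M_{xy}\ket x\ket y.\]
It \emph{realises $M$ as a join} if $\bra0\bra0G=\sum_{x,y}M_{xy}\bra x\bra y$. To perform a join, we apply $G$ and measure both registers. The join \emph{succeeds} if all outcomes are $0$.

Suppose that four registers are in state $\ket A\ket{A'}$ and that we perform a join realising $M$ on the middle two. Contracting the indices shows that the join succeeds with probability $\fro{AMA'}^2$, and that it then leaves the outer two registers in state $\ket{A''}$, where $A''=AMA'/\fro{AMA'}$.

Given $N$ with $\fro N=1$, we can complete its list of entries to a unitary as the first column or the first row, and apply Theorem~\ref{thm:SK}. This gives a circuit with $O(\log^c(1/\eta))$ gates that realises, as a state or as a join, a known matrix $M$ with
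\begin{equation}\label{eq:realise}
\fro M=1,\qquad\fro{M-N}\leq\eta.
\end{equation}

\section{Preparing states with exponential precision}\label{sec:states}

In this section we prove Proposition~\ref{prop:state}. Let $E=\ket0\bra0$ and $E^\perp=I-E$, and let $\Ball$ be the closed unit ball in the orthogonal complement of $\ket0$.

\subsection{Contraction and covering}

\begin{lemma}\label{lem:contract}
Suppose that $\norm{M-E}\leq1/10$. There is a map $\Psi_M:\Ball\to\Ball$ such that $Mv(z)$ is a non-zero multiple of $v(\Psi_M(z))$ for all $z\in\Ball$. It satisfies $\norm{\Psi_M(z)-\Psi_M(z')}\leq\frac12\norm{z-z'}$ for all $z,z'\in\Ball$.
\end{lemma}
\begin{proof}
Let $\Delta=M-E$, so that $Mv(z)=\ket0+\Delta v(z)$. Define
\[\Psi_M(z)=\frac{E^\perp\Delta v(z)}{1+\bra0\Delta v(z)}.\]
On $\Ball$ we have $\norm{\Delta v(z)}\leq\sqrt2/10<1/7$. So the denominator has modulus at least $6/7$, and $\norm{\Psi_M(z)}\leq1/6$. By the quotient rule, the derivative of $\Psi_M$ has norm at most $\frac1{10}\cdot\frac76+\frac17\cdot\frac1{10}\cdot(\frac76)^2<\frac12$. The Lipschitz bound follows because $\Ball$ is convex.
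\end{proof}

The next lemma is the covering property. We need it for two balls of different radii, and we need it to be robust to errors in the matrix.

\begin{lemma}\label{lem:cover}
Let $\sigma,\sigma'\in(0,1/10]$ and let $z\in\Ball$ satisfy $\norm z\leq\sigma/4$. Put
\[\lambda=\frac{\sigma}{4\sqrt D},\qquad N_0=E+z\bra0+\lambda E^\perp,\qquad N=\frac{N_0}{\fro{N_0}}.\]
Every matrix $M$ with $\fro{M-N}\leq\lambda\sigma'/20$ has the following properties.
\begin{enumerate}
\item $\fro{M-E}\leq\sigma$.
\item $M$ is invertible and $\norm{M^{-1}}\leq3/\lambda$.
\item There is a $z'\in\Ball$ with $\norm{z'}\leq\sigma'/8$ and $\Psi_M(z')=z$.
\end{enumerate}
\end{lemma}
\begin{proof}
The matrix $N_0-E$ is orthogonal to $E$ in the Frobenius inner product, and $\fro{N_0-E}^2=\norm z^2+\lambda^2(D-1)\leq\sigma^2/8$. Hence $1\leq\fro{N_0}\leq1+\sigma^2/16$, and
\[\fro{N-E}\leq\sigma/\sqrt8+\sigma^2/16\leq\sigma/2.\]
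Since $\lambda\sigma'/20\leq\sigma/2$, the first item follows.

We have $N_0^{-1}=E+\lambda^{-1}(E^\perp-z\bra0)$, which gives $\norm{N^{-1}}\leq2/\lambda$. So $M=N(I+\Theta)$ with $\norm\Theta\leq\sigma'/10$, and the second item follows.

Finally, $N\ket0$ is a non-zero multiple of $v(z)$. Therefore $M^{-1}v(z)$ is a non-zero multiple of $(I+\Theta)^{-1}\ket0=\ket0+w$, where $\norm w\leq\sigma'/9$. The vector $z'=E^\perp w/(1+\bra0w)$ has norm at most $\sigma'/8$, and $Mv(z')$ is a multiple of $v(z)$.
\end{proof}

We now run the backward recursion of~\cite{BGGS}, with a radius that varies from step to step.

\begin{lemma}\label{lem:chain}
Let $L\geq1$ and let $\sigma_1,\ldots,\sigma_{2L}\in(0,1/10]$ and $\delta>0$ be rational. Let $z\in\Ball$ have rational coordinates and satisfy $\norm z\leq\sigma_1/4$. In time polynomial in $L$ and the bit-size of these data, one can find circuits realising matrices $M_1,\ldots,M_{2L-1}$, as states for odd $j$ and as joins for even $j$, such that
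\begin{enumerate}
\item $\fro{M_j}=1$ and $\fro{M_j-E}\leq\sigma_j$,
\item the $j$-th circuit has $O\big(\log^c(1/\sigma_j)+\log^c(1/\sigma_{j+1})\big)$ gates, and
\item $M_1\cdots M_{2L-1}\ket0$ is a non-zero multiple of $v(w)$ for some $w\in\Ball$ with $\norm{w-z}\leq2^{-(2L-1)}+\delta/2$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $z_0=z$. For $j=1,\ldots,2L-1$ in turn, suppose that we have $z_{j-1}$ with $\norm{z_{j-1}}\leq\sigma_j/4$. Form the matrix $N$ of Lemma~\ref{lem:cover} for $(\sigma_j,\sigma_{j+1},z_{j-1})$. Use~\eqref{eq:realise}, with $\eta=\sigma_j\sigma_{j+1}/(80\sqrt D)$, to find a circuit realising a matrix $M_j$. The first two items hold for this circuit.

Lemma~\ref{lem:cover} gives a point $z_j'$ with $\norm{z_j'}\leq\sigma_{j+1}/8$ and $\Psi_{M_j}(z_j')=z_{j-1}$. Let $z_j\perp\ket0$ be a rational approximation to $z_j'$ with error at most $\min\{\delta/2,\sigma_{j+1}/8\}$. Then $\norm{z_j}\leq\sigma_{j+1}/4$, so the recursion can continue. The point $z_j'$ is read off from $M_j^{-1}v(z_{j-1})$, and $\norm{M_j^{-1}}=O(1/\sigma_j)$, so $z_j$ can be computed in polynomial time.

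Now set $w_{2L-1}=0$ and $w_{j-1}=\Psi_{M_j}(w_j)$. By Lemma~\ref{lem:contract}, $M_1\cdots M_{2L-1}\ket0$ is a non-zero multiple of $v(w_0)$, and
\[\norm{w_{j-1}-z_{j-1}}\leq\tfrac12\norm{w_j-z_j'}\leq\tfrac12\norm{w_j-z_j}+\delta/4.\]
Since $\norm{w_{2L-1}-z_{2L-1}}\leq1$, the third item holds with $w=w_0$.
\end{proof}

\subsection{The probability that a join succeeds}

The reliability of a join depends only on the three matrices at the junction, however long the two blocks are. This is a consequence of the following lemma.

\begin{lemma}\label{lem:ends}
Suppose that $\fro{M_j}=1$ and $\fro{M_j-E}\leq\sigma_j\leq1/10$ for $1\leq j\leq s$. Then $A=M_1\cdots M_s$ is non-zero, and
\[\fro{E^\perp A}\leq2\sigma_1\fro A,\qquad\fro{AE^\perp}\leq2\sigma_s\fro A.\]
\end{lemma}
\begin{proof}
We prove that $A\neq0$ and the first inequality by induction on $s$. The second inequality then follows by transposition. The case $s=1$ is immediate. Otherwise, write $A=M_1A'$. By induction, $A'\neq0$ and $\fro{E^\perp A'}\leq\frac15\fro{A'}$, so
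\[\fro A\geq\fro{EA'}-\sigma_1\fro{A'}\geq\tfrac7{10}\fro{A'}>0.\]
On the other hand, $\fro{E^\perp A}=\fro{E^\perp(M_1-E)A'}\leq\sigma_1\fro{A'}\leq2\sigma_1\fro A$.
\end{proof}

\begin{lemma}\label{lem:join}
Let $A$ and $A'$ be products as in Lemma~\ref{lem:ends}, rescaled so that $\fro A=\fro{A'}=1$. Let $\tau\leq1/10$. Suppose that the last factor of $A$, the first factor of $A'$ and a matrix $M$ are all within $\tau$ of $E$ in Frobenius norm. Then $\fro{AMA'}^2\geq1-4\tau$.
\end{lemma}
\begin{proof}
Since $E$ has rank one, $\fro{AEA'}=\fro{AE}\,\fro{EA'}$. By Lemma~\ref{lem:ends} and Pythagoras' theorem, both factors are at least $\sqrt{1-4\tau^2}$. Hence $\fro{AMA'}\geq1-4\tau^2-\tau\geq1-2\tau$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:state}}\label{sec:stateproof}

\begin{proof}
Let $k=\lceil\log_2(1/\delta)\rceil+2$.

\medskip\noindent\textbf{Block lengths.} Starting from $L_0=1$, define
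\[r_i=2^{\lceil L_{i-1}^{1/(2c)}\rceil},\qquad L_i=r_iL_{i-1}.\]
Let $h$ be the least index with $L_h\geq k$. Since $r_1=L_1=2<k$, we have $h\geq2$. Now decrease $r_h$ to $\lceil k/L_{h-1}\rceil$, which is still at least $2$, and redefine $L_h=r_hL_{h-1}$. Then $L:=L_h$ satisfies $k\leq L<2k$. Also $L_i\geq2^i$ for all $i\leq h$. Before the last level is shortened, we have $L_{i+2}\geq2^{L_i}$ as soon as $L_i$ exceeds a constant depending on $c$. Hence $h=O(\log^*k)$.

Consider a row of $L$ states with a join between each consecutive pair. The $p$-th state has index $j=2p-1$, and the $p$-th join has index $j=2p$. For $0\leq i\leq h$, cut the row into \emph{blocks of level $i$}, each consisting of $L_i$ consecutive states and the joins between them. The \emph{level} of the $p$-th join is the least $i$ such that $L_i$ does not divide $p$. Thus, for $i\geq1$, a block of level $i$ consists of $r_i$ blocks of level $i-1$, separated by $r_i-1$ joins of level $i$.

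\medskip\noindent\textbf{Choosing the matrices.} Let
\[\tau_i=\frac1{10\cdot2^i\,r_i}\qquad(1\leq i\leq h).\]
If $j$ is the index of a join of level $i$, put $\sigma_j=\tau_i$. If $j$ is the index of a state, let $\sigma_j$ be the minimum of the values given to the adjacent joins. Put $\sigma_{2L}=1/10$. The first join has level $1$, so $\sigma_1=\tau_1=1/40$ and $\norm z\leq\sigma_1/4$. We can therefore apply Lemma~\ref{lem:chain} to obtain circuits for $M_1,\ldots,M_{2L-1}$. Every $\sigma_j$ is at least an inverse polynomial in $k$, so this takes polynomial time.

Let $S$ be the total cost of performing each state preparation and each join once, including the $O(1)$ resets or measurements that each involves. The value $\sigma_j$ of a join influences the gate bounds of only $O(1)$ circuits. There are at most $L/L_{i-1}$ joins of level $i$, and $\log(1/\tau_i)=O(i+L_{i-1}^{1/(2c)})$. Hence
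\begin{equation}\label{eq:total}
S=O\Big(L+\sum_{i=1}^h\frac L{L_{i-1}}\big(i^c+L_{i-1}^{1/2}\big)\Big)=O(L),
\end{equation}
because $L_{i-1}\geq2^{i-1}$.

\medskip\noindent\textbf{The circuit.} We define a recursive procedure that \emph{builds} a block. It leaves two registers in the state $\ket A$, where $A$ is the normalised product of the matrices of the block.
\begin{itemize}
\item To build a block of level $0$, reset two free registers and apply the circuit for its state.
\item To build a block of level $i\geq1$, make \emph{attempts} until one succeeds. An attempt first builds the leftmost sub-block. Then, for each further sub-block in order, it builds that sub-block on free registers and joins it to the part assembled so far. The two measured registers become free. If a join fails, then the attempt fails and all its registers become free.
\end{itemize}
The procedure is correct by Section~\ref{sec:realise}. Freed registers are not entangled with registers in use, so resetting them does no harm. Each level holds two registers while it calls the level below. So $2(h+1)$ registers suffice, which is $O(\log^*(1/\delta))$ qubits.

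The whole circuit builds the block of level $h$ and measures its right register. It halts if all outcomes are $0$, and otherwise starts again. When it halts, the left register holds the normalisation of $M_1\cdots M_{2L-1}\ket0$. Up to phase this is $\hat v(w)$, where $\norm{w-z}\leq2^{-(2L-1)}+\delta/2\leq\delta$. Normalisation does not increase distances between vectors of norm at least $1$, so $\norm{\hat v(w)-\hat v(z)}\leq\delta$.

\medskip\noindent\textbf{Expected cost.} By the choice of the $\sigma_j$, Lemma~\ref{lem:join} applies with $\tau=\tau_i$ to every join of level $i$. An attempt at level $i$ therefore succeeds with probability at least
\[s_i:=1-4r_i\tau_i=1-\tfrac25\,2^{-i}.\]
Successive attempts are independent and identically distributed. Each builds every sub-block at most once and performs each of its own joins at most once. By Wald's identity, the expected cost of building a block of level $i$ is at most $1/s_i$ times the sum of the expected costs of its sub-blocks and the costs of its joins. By induction, the expected cost of building the top block is at most
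\[S\prod_{i=1}^h s_i^{-1}\leq\tfrac53S.\]
If $A$ is the matrix of the top block, then the final measurement succeeds with probability $\fro{AE}^2$, which is at least $24/25$ by Lemma~\ref{lem:ends}. By~\eqref{eq:total}, the total expected cost is $O(L)=O(\log(1/\delta))$.
\end{proof}

\section{Cancelling the error of the coupling circuit}\label{sec:inject}

In this section we prove Proposition~\ref{prop:inject}. Let $d=2^n$ and $\nu=d^2-1$. Let $P_1,\ldots,P_\nu$ be the non-identity Hermitian Pauli operators on $n$ qubits. They satisfy $\tr(P_\alpha P_\beta)=d\,\delta_{\alpha\beta}$, and a Hermitian matrix $H$ is scalar if and only if $\tr(P_\alpha H)=0$ for all $\alpha$.

\subsection{The ideal coupling}

Since $2^t\geq1+t\nu$, we can choose distinct computational basis states $\ket{q,\alpha}$ of the program register, for $1\leq q\leq t$ and $1\leq\alpha\leq\nu$, all different from $\ket0$. Let $\mathsf{Sel}$ be the unitary that applies $P_\alpha$ to the data if the program is in state $\ket{q,\alpha}$, and does nothing for the other basis states.

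Let $\ket{e_q}=\ket{0^{q-1}10^{t-q}}$ for $1\leq q\leq t$, and let $\ket u=\sum_q\ket{e_q}$. Note that $\Pi_q\ket0=0$ and $\Pi_q\ket u=\ket{e_q}$ for $q\geq1$. Fix a unitary $B_0$ on the program register such that
\[B_0\ket0=\ket0,\qquad B_0\Big(\nu^{-1/2}\sum_{\alpha}\ket{q,\alpha}\Big)=\ket{e_q}\quad(1\leq q\leq t).\]
It exists because the vectors on each side are orthonormal. It satisfies $\bra0B_0\ket{q',\alpha}=0$ and $\bra{e_q}B_0\ket{q',\alpha}=\nu^{-1/2}\delta_{qq'}$. Define
\[B=\exp\big(b(\ket u\bra0-\ket0\bra u)\big)\,B_0,\qquad G_b=(B\otimes U)\,\mathsf{Sel}.\]
Expanding the exponential gives, for $1\leq q,q'\leq t$,
\begin{align}
\bra0B\ket0&=1+O(b^2), & \Pi_qB\ket0&=b\ket{e_q}+O(b^2),\label{eq:B1}\\
\bra0B\ket{q',\alpha}&=-b\,\nu^{-1/2}+O(b^2), & \bra0B^\dagger\Pi_qB\ket{q',\alpha}&=b\,\nu^{-1/2}\delta_{qq'}+O(b^2).\label{eq:B2}
\end{align}
The small rotation in $B$ deliberately gives every failure outcome an amplitude of about $b$. By~\eqref{eq:B2}, this allows the program to control every outcome to first order.

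\subsection{Proof of Proposition~\ref{prop:inject}}

\begin{proof}
For $\xi=(x,y)\in\R^{t\times\nu}\times\R^\nu$, let
\[\zeta_{q\alpha}=x_{q\alpha}+\mathrm{i}y_\alpha,\qquad z(\xi)=\sum_{q,\alpha}\zeta_{q\alpha}\ket{q,\alpha}.\]
Then $\norm{z(\xi)}\leq\sqrt t\,\norm\xi$. For a unitary $G$, let $J$ be the map $\psi\mapsto G(v(z(\xi))\otimes\psi)$, and define the $d\times d$ matrices
\[H_q=J^\dagger\Pi_qJ\quad(1\leq q\leq t),\qquad K=U^\dagger(\bra0\otimes I)J.\]
Let $\Phi_G$ be the map from $\R^{t\times\nu}\times\R^\nu$ to itself whose coordinates are
\[\frac1d\tr(P_\alpha H_q)\quad(1\leq q\leq t,\ 1\leq\alpha\leq\nu),\qquad\frac1d\operatorname{Im}\tr(P_\alpha K)\quad(1\leq\alpha\leq\nu).\]
We will find a zero of $\Phi_G$ and then show that it gives the required program.

\medskip\noindent\textbf{The linear part.} The map $\Phi_G$ is a polynomial of degree at most two, say
\[\Phi_G(\xi)=\Phi_G(0)+\Lambda_G\,\xi+Q_G(\xi),\]
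where $\Lambda_G$ is linear and $Q_G$ is homogeneous quadratic. Its coefficients are $O(1)$, and they change by $O(\norm{G-G'})$ when $G$ is replaced by another unitary $G'$. These bounds are uniform in $U$.

For $G=G_b$ we have
\[J=B\ket0\otimes U+\sum_{q',\alpha}\zeta_{q'\alpha}\,B\ket{q',\alpha}\otimes UP_\alpha.\]
At $\xi=0$, all the matrices $H_q$ and $K$ are scalar, so $\Phi_{G_b}(0)=0$. The parts of $H_q$ and $K$ that are linear in $\xi$ are, respectively,
\[\sum_{q',\alpha}2\operatorname{Re}\big(\zeta_{q'\alpha}\bra0B^\dagger\Pi_qB\ket{q',\alpha}\big)P_\alpha\qquad\text{and}\qquad\sum_{q',\alpha}\zeta_{q'\alpha}\bra0B\ket{q',\alpha}P_\alpha.\]
By~\eqref{eq:B2}, it follows that $\Lambda_{G_b}=b\Lambda+O(b^2)$, where
\[\Lambda(x,y)=\nu^{-1/2}(2x,-ty).\]
This map is invertible and does not depend on $b$ or $U$. Consequently, whenever $\norm{G-G_b}\leq b^4$,
\begin{equation}\label{eq:lin}
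\Phi_G(0)=O(b^4),\qquad\Lambda_G=b\Lambda+O(b^2).
\end{equation}

\medskip\noindent\textbf{Finding a zero.} Fix such a $G$ and let $T(\xi)=\xi-(b\Lambda)^{-1}\Phi_G(\xi)$. By~\eqref{eq:lin}, $T(0)=O(b^3)$. On the ball $\norm\xi\leq b^2$, the derivative of $Q_G$ is $O(b^2)$, so the derivative of $T$ is $O(b)$. If $b_0$ is small enough, then $\norm{T(0)}\leq b^2/4$ and $T$ is $\frac12$-Lipschitz on this ball. So $T$ maps the ball into the concentric ball of radius $3b^2/4$. By Banach's theorem it has a fixed point $\xi^*$ there, and $\Phi_G(\xi^*)=0$. Iterating $T$ from $0$ for $p+O(1)$ steps, with $O(p+\log(1/b))$ bits of working precision, gives $\xi^*$ to $p$ bits. Let $z=z(\xi^*)$, so that $\norm z\leq\sqrt t\,b^2$.

\medskip\noindent\textbf{Properties of the zero.} From now on $\xi=\xi^*$, so that $V=J/\norm{v(z)}$. Both $J$ and $V$ are within $O(b^2)$ of $B\ket0\otimes U$.

Each $H_q$ is Hermitian and orthogonal to all the $P_\alpha$, so it is scalar. Thus $V^\dagger\Pi_qV=p_qI$ for some $p_q$. By~\eqref{eq:B1}, $p_q=b^2+O(b^3)$. This gives Item~\ref{it:failure} if $b_0$ is small enough.

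The projectors~\eqref{eq:proj} sum to the identity, so
\[K^\dagger K=J^\dagger\Pi_0J=\norm{v(z)}^2I-\sum_{q=1}^tH_q\]
is scalar. By~\eqref{eq:B1} we also have $K=I+O(b^2)$. So $K$ is a non-zero multiple of a unitary. In particular it is normal, and its eigenvalues have equal moduli. Write $K=K_1+\mathrm{i}K_2$ with $K_1$ and $K_2$ Hermitian. Then $\tr(P_\alpha K_2)=\operatorname{Im}\tr(P_\alpha K)=0$ for all $\alpha$, so $K_2$ is scalar, and the eigenvalues of $K$ have equal imaginary parts. Their real parts are positive if $b_0$ is small enough. Hence they are all equal, and $K$ is scalar. This is Item~\ref{it:success}.
\end{proof}

\section{Compiling gates and circuits}\label{sec:main}

\subsection{A single gate}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix $t\geq n_0$ with $2^t\geq1+t(4^n-1)$. Let $b_0$ be as in Proposition~\ref{prop:inject}, decreased if necessary so that $b_0\leq1/2$ and $\sqrt t\,b_0^2\leq1/320$. Let $k=\lceil\log_2(1/\eps)\rceil$, and let $b$ be the largest integer power of $2$ that is at most $\min\{b_0,k^{-c/2}\}$.

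\medskip\noindent\textbf{The algorithm.} Use Theorem~\ref{thm:SK} to find a circuit $G$ with $\norm{G-G_b}\leq b^4$. It has $O(\log^ck)$ gates. Let $z$, $V$ and $p_1,\ldots,p_t$ be given by Proposition~\ref{prop:inject} for this $G$.

For $1\leq q\leq t$, the map $V_q=p_q^{-1/2}\,\Pi_qV$ is an isometry. It can be computed to $O(k)$ bits in polynomial time, because $p_q\geq b^2/2$. By completing orthonormal bases and applying Theorem~\ref{thm:SK}, we find a circuit $Y_q$ on $t+n$ qubits, with $O(k^c)$ gates, such that
\begin{equation}\label{eq:decode}
\norm{Y_qV_q-\ket0\otimes U}\leq\eps/8.
\end{equation}
The output of the algorithm is the following adaptive circuit.
\begin{enumerate}
\item Prepare a program state within $\eps/8$ of $\hat v(z)$, up to phase. To do so, run the circuit of Proposition~\ref{prop:state}, with $\delta=\eps/16$, for a rational vector within $\min\{\eps/16,1/320\}$ of $z$. If it has not halted after $k^c$ steps, abandon it, reset a register, and prepare such a state with $O(k^c)$ gates using Theorem~\ref{thm:SK}.
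\item Apply $G$ to the program and the data.
\item Measure the program qubits in order until an outcome is $1$. If there is no such outcome, halt. If the first one occurs at qubit $q$, apply $Y_q$ and halt.
\end{enumerate}
All of this is constructed in time polynomial in $k$. The number of ancillas is $O(\log^*(1/\eps))$, and every run has cost $O(k^c)$.

\medskip\noindent\textbf{Error.} Step~1 does not involve the data, and it produces a state within $\eps/4$ of $\hat v(z)\hat v(z)^\dagger$ in trace norm. So replacing the program by $\hat v(z)$ changes the channel by at most $\eps/4$. Let $\mathcal U$ be the channel of $U$ and let $p_0=1-\sum_{q\geq1}p_q$. After the replacement, outcome $0$ contributes exactly $p_0\,\mathcal U$ to the channel, by Proposition~\ref{prop:inject}. Outcome $q\geq1$ contributes $p_q$ times a channel that is within $\eps/4$ of $\mathcal U$, by~\eqref{eq:decode}. The total error is at most $\eps/2$.

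\medskip\noindent\textbf{Expected cost.} Let $X$ be the cost that the circuit of Proposition~\ref{prop:state} would incur if it were never abandoned. The alternative preparation, of cost $O(k^c)$, is used only if $X\geq k^c$. So Step~1 costs $O(X)$, which is $O(k)$ in expectation. Step~2 costs $O(\log^ck)=O(k)$. For every input, a circuit $Y_q$ is applied with probability at most $2tb^2+\eps/4=O(k^{-c})$. So the expected cost of Step~3 is $O(1)$. The total is $O(k)$, and only Steps~2 and~3 act on the data.
\end{proof}

\begin{remarkno}
A constant number of ancillas suffices for expected cost $O(k\log^ck)$. In Section~\ref{sec:stateproof}, use a single level with $r_1=L$. All the $\sigma_j$ with $j<2L$ are then $1/(20L)$, so $S=O(k\log^ck)$. The condition on $z$ becomes $\norm z\leq1/(80L)$, and we can meet it by taking $b^2$ to be at most a small constant times $1/k$.
\end{remarkno}

\subsection{Circuits with many gates}

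\begin{proof}[Proof of Corollary~\ref{cor:circuits}]
Compile each of the $m$ gates by Theorem~\ref{thm:main} with error $\eps/(2m)$, resetting the ancillas between gates. The composition has error at most $\eps/2$. Let $k=\log(m/\eps)$ and let $X_i$ be the cost of the $i$-th gate. There are $\mu=O(k)$ and $\beta=O(k^c)$ such that $X_i\leq\beta$ always, and $\mathbb E[X_i\mid\text{past}]\leq\mu$. The latter holds because the bound in Theorem~\ref{thm:main} is valid for every input state.

Since $e^x\leq1+2x$ on $[0,1]$, we have $\mathbb E[e^{X_i/\beta}\mid\text{past}]\leq e^{2\mu/\beta}$. By Markov's inequality,
\[\Pr\Big[\sum_iX_i>2m\mu+\beta\ln(4/\eps)\Big]\leq\eps/4\]
for every input. Let the controller halt rather than exceed this cost. This changes the channel by at most $\eps/2$ in diamond norm, and every run now has cost $O(mk+k^{c+1})$.
\end{proof}

\section{The lower bound}\label{sec:lower}

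The proof follows the strategy of~\cite{BCHK}: a short run cannot produce a probability that is very small but non-zero.

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $\mathbb K$ be a number field, of degree $g$, that contains the entries of the gates and of their adjoints. Let $Q$ be a positive integer whose products with all these entries are algebraic integers. Let $R\geq2$ bound the operator norms of the images of the gates and their adjoints under all embeddings of $\mathbb K$ into $\C$. Put $\kappa=2g\log_2(QR)$.

A reset has Kraus operators $\ket0\bra0$ and $\ket0\bra1$. Include the choice between them in the record of a run. A record of cost $\ell$ then corresponds to a product $W$ of $\ell$ operators, each of which is a gate or a $0/1$ matrix of norm $1$. Start the data qubit in state $\ket0$, and let $\Pi$ be the projector onto the data qubit being $1$. The probability of obtaining this record and then reading $1$ is
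\[\pi=\bra{0\cdots0}W^\dagger\,\Pi\,W\ket{0\cdots0}.\]
The number $Q^{2\ell}\pi$ is an algebraic integer in $\mathbb K$, and its conjugates have modulus at most $(QR)^{2\ell}$. If it is non-zero, then its field norm has modulus at least $1$. Hence $\pi=0$ or $\pi\geq2^{-\kappa\ell}$. The same alternative holds for the conditional probability of reading $1$, given a record of positive probability.

Let $\eps<1/16$ and choose $U$ with $U\ket0=\ket\phi=\cos\theta\ket0+\sin\theta\ket1$, where $\sin\theta=2\sqrt\eps$. Let $\Pi_\phi$ be the projector onto the data qubit being in state $\ket\phi$. For a record with normalised final state $\psi$, let $f=\norm{(I-\Pi_\phi)\psi}^2$. If the circuit has error $\eps$, then the expectation of $f$ is at most $\eps$.

Suppose that the expected cost $T$ satisfies $2^{-2\kappa T}\geq16\eps$. With probability at least $1/2$, the run has cost at most $2T$. For such a run there are two cases. If $\Pi\psi=0$, then $f=\sin^2\theta$. Otherwise $\norm{\Pi\psi}\geq4\sqrt\eps=2\sin\theta$, while
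\[\norm{\Pi\psi}\leq\norm{\Pi\,\Pi_\phi\psi}+\norm{(I-\Pi_\phi)\psi}\leq\sin\theta+\sqrt f.\]
In both cases $f\geq\sin^2\theta=4\eps$. So the expectation of $f$ is at least $2\eps$, a contradiction. We conclude that $T>\log_2(1/(16\eps))/(2\kappa)$.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{BCHK} M.~Beverland, E.~Campbell, M.~Howard and V.~Kliuchnikov. Lower bounds on the non-Clifford resources for quantum computations. arXiv:1904.01124.

\bibitem{BGGS} I.~Bez\'akov\'a, A.~Galanis, L.~A.~Goldberg and D.~\v{S}tefankovi\v{c}. Inapproximability of the independent set polynomial in the complex plane. STOC 2018; arXiv:1711.00282.

\bibitem{BRS} A.~Bocharov, M.~Roetteler and K.~M.~Svore. Efficient synthesis of probabilistic quantum circuits with fallback. \emph{Phys. Rev. A} 91, 2015.

\bibitem{BGT} A.~Bouland and T.~Giurgic\u{a}-Tiron. Efficient universal quantum compilation: an inverse-free Solovay--Kitaev algorithm. arXiv:2112.02040.

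\bibitem{BSZ} A.~Bouland, V.~Shyaka and C.~Zhang. Breaking the cubic barrier for the inverse-free Solovay--Kitaev algorithm. arXiv:2610.03655.

\bibitem{BG} J.~Bourgain and A.~Gamburd. A spectral gap theorem in $\mathrm{SU}(d)$. \emph{J. Eur. Math. Soc.} 14, 2012.

\bibitem{BDCZ} H.-J.~Briegel, W.~D\"ur, J.~I.~Cirac and P.~Zoller. Quantum repeaters: the role of imperfect local operations in quantum communication. \emph{Phys. Rev. Lett.} 81, 1998.

\bibitem{Chau} H.~F.~Chau. Efficient fault-tolerant single qubit gate approximation and universal quantum computation without using the Solovay--Kitaev theorem. arXiv:2406.04846.

\bibitem{CW} A.~M.~Childs and N.~Wiebe. Hamiltonian simulation using linear combinations of unitary operations. \emph{Quantum Inf. Comput.} 12, 2012.

\bibitem{DN} C.~M.~Dawson and M.~A.~Nielsen. The Solovay--Kitaev algorithm. \emph{Quantum Inf. Comput.} 6, 2006.

\bibitem{GC} D.~Gottesman and I.~L.~Chuang. Demonstrating the viability of universal quantum computation using teleportation and single-qubit operations. \emph{Nature} 402, 1999.

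\bibitem{HRC} A.~W.~Harrow, B.~Recht and I.~L.~Chuang. Efficient discrete approximations of quantum gates. \emph{J. Math. Phys.} 43, 2002.

\bibitem{HL} C.~Hindlycke and J.-\AA.~Larsson. Single-qubit rotation algorithm with logarithmic Toffoli count and gate depth. arXiv:2404.05618.

\bibitem{Kitaev} A.~Yu.~Kitaev. Quantum computations: algorithms and error correction. \emph{Russian Math. Surveys} 52, 1997.

\bibitem{KSV} A.~Yu.~Kitaev, A.~H.~Shen and M.~N.~Vyalyi. \emph{Classical and Quantum Computation}. American Mathematical Society, 2002.

\bibitem{KMM} V.~Kliuchnikov, D.~Maslov and M.~Mosca. Asymptotically optimal approximation of single qubit unitaries by Clifford and $T$ circuits using a constant number of ancillary qubits. \emph{Phys. Rev. Lett.} 110, 190502, 2013.

\bibitem{Kuperberg} G.~Kuperberg. Breaking the cubic barrier in the Solovay--Kitaev algorithm. arXiv:2306.13158.

\bibitem{NCaves} M.~A.~Nielsen and C.~M.~Caves. Reversible quantum operations and their application to teleportation. \emph{Phys. Rev. A} 55, 1997.

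\bibitem{NC} M.~A.~Nielsen and I.~L.~Chuang. \emph{Quantum Computation and Quantum Information}. Cambridge University Press, 2000.

\bibitem{PS} A.~Paetznick and K.~M.~Svore. Repeat-until-success: non-deterministic decomposition of single-qubit unitaries. \emph{Quantum Inf. Comput.} 14, 2014.

\bibitem{RS} N.~J.~Ross and P.~Selinger. Optimal ancilla-free Clifford+$T$ approximation of $z$-rotations. \emph{Quantum Inf. Comput.} 16, 2016.

\end{thebibliography}

\end{document}
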